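\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The longest shortest fence in dimension three]{The longest shortest fence in dimension three and the Poincar\'e--Sobolev constant in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convex body in $\R^3$ can be cut into two parts of equal volume by a surface whose area is at most that of the equatorial disk of the ball of the same volume, and that the ball is the only extremal body. This is the three-dimensional case of the fence problem, solved in the plane by Esposito, Ferone, Kawohl, Nitsch and Trombetti [\emph{Arch.~Ration.~Mech.~Anal.} \textbf{206} (2012), 821--851]. We also extend their Poincar\'e--Sobolev inequality in $BV$ from planar convex sets to all bounded open sets in all dimensions. Both inequalities come with an explicit remainder, quadratic in the Fraenkel asymmetry.
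\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\geq2$, be a nonempty bounded open set, and let $P(E;\Omega)$ be the relative perimeter of $E$ in $\Omega$. The least area of a fence that bisects $\Omega$ is
\[
L(\Omega):=\inf\big\{P(E;\Omega):\ E\subset\Omega,\ |E|=|\Omega|/2\big\}.
\]
A related analytic quantity is the best constant in the Poincar\'e--Sobolev inequality for functions of bounded variation,
\[
I_p(\Omega):=\inf\frac{|Dv|(\Omega)}{\|v-v_\Omega\|_{L^p(\Omega)}},\qquad 1\leq p\leq\frac n{n-1}.
\]
Here $v_\Omega$ is the mean value of $v$, and $v$ runs over the nonconstant functions in $BV(\Omega)\cap L^p(\Omega)$. Both quantities are $L^1$ counterparts of the first nontrivial Neumann eigenvalue.

Szeg\H{o} \cite{Sz} and Weinberger \cite{We} proved that the ball maximizes that eigenvalue under a volume constraint. Freitas and Laugesen \cite{FL} extended Weinberger's mass transplantation argument to the second Robin eigenvalue, for a range of negative parameters. Quantitative versions were obtained by Brasco and Pratelli \cite{BP} in the Neumann case and by Chen, Song and Zou \cite{CSZ} in the Robin case. They are stated in terms of the Fraenkel asymmetry
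\[
\A(\Omega):=\min\left\{\frac{|\Omega\Delta B|}{|B|}:\ B\text{ is a ball},\ |B|=|\Omega|\right\}.
\]
For other operators the picture is less complete. See \cite{BNT} for the $p$-Laplacian, and \cite{BoPa} for the failure of the inequality for the fractional Laplacian.

The fence problem asks whether the ball maximizes $L$ among convex sets of given volume. It goes back to P\'olya \cite{Po}, see also \cite[Problem A26]{CFG}, and it is the half-volume case of the convex body isoperimetric conjecture \cite{Be}. For centrally symmetric sets it suffices to average over the hyperplanes through the center. Without symmetry the problem is delicate even in the plane, where the shortest bisecting \emph{chord} is longest for the Auerbach triangle and not for the disk \cite{EFKNT,FP}. The planar problem was solved in 2012.

\medskip
\noindent{\bf Theorem A.} \cite{EFKNT}
{\it Let $K\subset\R^2$ be a bounded open convex set and $B$ a disk of the same area. Then $L(K)\leq L(B)$, with equality only for disks. Moreover, $I_2(K)\leq I_2(B)$.}
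\medskip

The proof of Theorem A analyses families of circular arcs and is specific to the plane. As far as we know, both inequalities have remained open in dimension three, and the second has remained open for nonconvex sets even in the plane. Our main result solves the fence problem in $\R^3$.

\begin{theorem}\label{thm:fence}
Let $K\subset\R^3$ be a bounded open convex set and $B$ a ball of the same volume. Then
\[
L(B)-L(K)\geq\frac{L(B)}{12000}\,\A(K)^2.
\]
In particular $L(K)\leq\pi\big(3|K|/4\pi\big)^{2/3}$, with equality if and only if $K$ is a ball.
\end{theorem}

For $2/3\leq s\leq1$, let $h_s(K)$ be the infimum of $P(E;K)/|E|^s$ over $E\subset K$ with $0<|E|\leq|K|/2$. Then $h_{2/3}$ is the relative isoperimetric constant, and $h_1$ is the Cheeger constant, that is, the first nontrivial Neumann eigenvalue of the $1$-Laplacian.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:fence}, for $2/3\leq s\leq1$,
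\[
h_s(B)-h_s(K)\geq\frac{h_s(B)}{12000}\,\A(K)^2.
\]
\end{corollary}

For the Poincar\'e--Sobolev constant we need neither convexity nor a restriction on the dimension.

\begin{theorem}\label{thm:PS}
Let $\Omega\subset\R^n$, $n\geq2$, be a nonempty bounded open set and $B$ a ball of the same volume. Then for $1\leq p\leq n/(n-1)$,
\[
I_p(B)-I_p(\Omega)\geq\frac{n-1}{264\,n^2}\,I_p(B)\,\A(\Omega)^2.
\]
\end{theorem}

\begin{remark}
We do not settle the fence problem for $n\geq4$, for nonconvex sets, or for volume fractions other than $1/2$. We make no claim that the constants, or the exponent $2$, are optimal.
\end{remark}

Our starting point is the idea of \cite{BP,CSZ}: center the trial functions as Weinberger does, and keep the remainder in the mass transplantation. Our trial functions are the indicators of all half-spaces through one point. The choice of the point gives only $n$ orthogonality conditions, so these half-spaces do not bisect the set. In \cite{BP,CSZ} the remainder is the stability term. Here we spend most of it on this imbalance. For Theorem \ref{thm:fence} we also deform each plane into a low cone, which removes a small imbalance at quadratic cost.

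Section 2 recalls two known results. In Section 3 we compare the remainder with the imbalance and prove Theorem \ref{thm:PS}. Section 4 contains the proofs of Theorem \ref{thm:fence} and Corollary \ref{cor}.

\section{Preliminaries on balls and convex sets}

Let $\B$ be the unit ball of $\R^n$ centered at the origin, and let $\omega_n=|\B|$.

\begin{proposition}[Constants of the ball]\cite{BS,Ci}\label{prop:ball}
If $B\subset\R^n$ is a ball of radius $R$ and $1\leq p\leq n/(n-1)$, then
\[
L(B)=\omega_{n-1}R^{n-1},\qquad I_p(B)=2\omega_{n-1}R^{n-1}|B|^{-1/p}.
\]
Both values are attained by half-balls.
\end{proposition}

The formula for $I_p(B)$ with $p<n/(n-1)$ follows from the case $p=n/(n-1)$ by H\"older's inequality, which is an equality for the indicator of a half-ball minus its mean.

\begin{proposition}[Concavity of the profile]\cite{Ku,Mi,RV}\label{prop:concave}
Let $K\subset\R^n$ be a bounded open convex set and $J(v)=\inf\{P(E;K):E\subset K,\ |E|=v\}$. Then $J^{n/(n-1)}$ is concave on $(0,|K|)$. Consequently,
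\begin{equation}\label{eq:profile}
P(E;K)\geq L(K)(1-2r)^{\frac{n-1}n}\quad\text{if }\ |E|=\big(\tfrac12-r\big)|K|,\quad 0\leq r<\tfrac12.
\end{equation}
\end{proposition}

We write $\av{\cdot}$ for the mean over $\Sp^{n-1}$, and $\av{\cdot}_\theta$ for the mean over $\Sp^{n-1}\cap\theta^\perp$. The mean of $\av{v}_\theta$ over $\theta$ is $\av v$. Norms on the sphere refer to the uniform probability measure. For a function $h$ on $[-1,1]$, $\av h$ is the mean of $\xi\mapsto h(\xi_1)$. When $n=3$, the coordinate $\xi_1$ is uniformly distributed on $[-1,1]$.

\section{Stability for the Poincar\'e--Sobolev constant}

By scaling we assume $|\Omega|=\omega_n$, and we put $q=(n-1)/n$. Following \cite{We}, we place the origin at a minimum point of $z\mapsto\int_\Omega|x-z|\,dx$, so that $\int_\Omega x/|x|\,dx=0$. The angular density
\[
U(\xi):=n\int_0^\infty\mathbf 1_\Omega(r\xi)\,r^{n-1}dr
\]
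then satisfies
\begin{equation}\label{eq:center}
\av U=1,\qquad\av{U\xi}=0.
\end{equation}
The normalized area and the imbalance of the cut $\theta^\perp$ are
\[
a(\theta):=\frac{\mathcal H^{n-1}(\Omega\cap\theta^\perp)}{\omega_{n-1}},\qquad
m(\theta):=\frac{|\Omega\cap\{x\cdot\theta>0\}|}{|\Omega|}-\frac12=\frac12\av{U\sgn(\xi\cdot\theta)}.
\]
The two numbers that we compare are
\[
\Gamma:=1-\av a\qquad\text{and}\qquad y:=\|m\|_2.
\]
The first is the remainder in the mass transplantation.

\begin{lemma}\label{lem:transplant}
We have $1-\Gamma\leq\av{U^q}$ and $\Gamma\geq\frac{n-1}{8n^2}\A(\Omega)^2$.
\end{lemma}

\begin{proof}
Let $V(\xi)=(n-1)\int_0^\infty\mathbf 1_\Omega(r\xi)r^{n-2}dr$. Then $a(\theta)=\av V_\theta$, so
\[
1-\Gamma=\av V=\frac q{\omega_n}\int_\Omega\frac{dx}{|x|}.
\]
Among subsets of $(0,\infty)$ with given $\int r^{n-1}dr$, an interval starting at $0$ maximizes $\int r^{n-2}dr$. Hence $V\leq U^q$, which is the first claim.

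Let $\beta=|\B\setminus\Omega|/\omega_n\geq\A(\Omega)/2$. Since $|\B\setminus\Omega|=|\Omega\setminus\B|$,
\[
\Gamma=\frac q{\omega_n}\int_{\B\Delta\Omega}\left|\frac1{|x|}-1\right|dx\geq1-(1-\beta)^q-q\beta\geq\frac{q(1-q)}2\beta^2.
\]
Here we dropped $\Omega\setminus\B$ and replaced $\B\setminus\Omega$ by the outer shell of $\B$ of the same volume.
\end{proof}

To estimate $y$, consider the self-adjoint operator $Hv(\theta)=\frac12\av{v\sgn(\xi\cdot\theta)}$. It acts on spherical harmonics of degree $\ell$ as multiplication by a number $b_\ell$, which vanishes for even $\ell$. Also $b_1=\frac12\av{|\xi_1|}$.

Two unit vectors at angle $\phi$ are separated by a random hyperplane through the origin with probability $\phi/\pi$. Therefore $H^2$ has kernel $\frac1{2\pi}\arcsin(\xi\cdot\eta)$. Let $\Pi$ be the projection onto linear functions, whose kernel is $n\,\xi\cdot\eta$, and let $H_0=H(1-\Pi)$. Then $H_0^2$ has kernel $k(\xi\cdot\eta)$, where
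\[
k(t):=\frac{\arcsin t}{2\pi}-nb_1^2t.
\]
We also use
\[
\tilde k(t):=\frac{\arcsin t-t}{2\pi},\qquad c:=\tilde k(1)=\frac{\pi-2}{4\pi}<\frac1{11}.
\]
The Taylor series of $\arcsin$ shows that $|\tilde k(t)|\leq c|t|^3\leq ct^2$. Moreover $b_1^2-\frac1{2\pi n}=\av{t\tilde k(t)}>0$. Thus $\tilde k-k$ is a positive multiple of $t$, and $k(1)<c$.

\begin{lemma}\label{lem:psi}
We have $y^2\leq k(1)$. There is an odd function $\psi$ on $\Sp^{n-1}$ with $\av{U\psi}=y$ and $\|\psi\|_\infty^2\leq k(1)$ which has the following properties.
\begin{itemize}
\item[(i)] $\av{\psi^j}\leq c^{j/2}\av{\xi_1^j}$ for every even $j\geq2$.
\item[(ii)] If $n=2$, then $k(1)<\frac1{20}$ and $\av{\psi^2}\leq\frac1{9\pi^2}$.
\item[(iii)] If $n=3$, then $k(1)=\frac1{16}$, $\av{\psi^2}\leq\frac1{256}$ and $\av{\psi^4}\leq\frac1{8000}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:center}, $m=HU=H_0U$. The kernel of $H_0$ has $L^2$ norm $\sqrt{k(1)}$ in each variable. So $H_0$ maps $L^1$ to $L^2$, and $L^2$ to $L^\infty$, with norm at most $\sqrt{k(1)}$. In particular $y^2\leq k(1)$.

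If $y=0$, take $\psi=0$. Otherwise let $\psi=H_0(m/y)$. Then $\psi$ is odd, $\|\psi\|_\infty^2\leq k(1)$, and $\av{U\psi}=\av{m^2}/y=y$.

For bounded $v$, the Cauchy--Schwarz inequality gives
\[
\av{v\psi}^2\leq\|H_0v\|_2^2=\iint k(\xi\cdot\eta)v(\xi)v(\eta)\leq\iint\tilde k(\xi\cdot\eta)v(\xi)v(\eta).
\]
By Young's convolution inequality on the sphere, the double integral with kernel $h\in\{k,\tilde k\}$ is at most $\av{|h|^{j/2}}^{2/j}\|v\|^2_{j/(j-1)}$. By duality,
\begin{equation}\label{eq:young}
\av{\psi^j}\leq\min\big\{\av{|k|^{j/2}},\av{|\tilde k|^{j/2}}\big\},\qquad j=2,4,\dots
\end{equation}
This proves (i). We also have $\|\psi\|_2\leq\sup_{\ell\geq3}|b_\ell|$.

For $n=2$, $|b_\ell|=1/(\pi\ell)$ for odd $\ell$, and $k(1)=\frac14-\frac2{\pi^2}$. This proves (ii).

For $n=3$ and odd $\ell$, $b_\ell=\frac12\int_0^1P_\ell$, where $P_\ell$ is the Legendre polynomial. So $b_1=\frac14$, $b_3=-\frac1{16}$ and $k(1)=\frac1{16}$. Since $\sum_{\ell\geq3}(2\ell+1)b_\ell^2=k(1)$, we get $11b_\ell^2\leq\frac9{256}$ for $\ell\geq5$. Hence $\|\psi\|_2\leq\frac1{16}$. Finally, $\int_0^1\arcsin^2t\,dt=\frac{\pi^2}4-2$ and $\int_0^1t\arcsin t\,dt=\frac\pi8$, so
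\[
\av{k^2}=\frac{13}{256}-\frac1{2\pi^2}=0.0001206\ldots<\frac1{8000}.
\]
Now \eqref{eq:young} with $j=4$ completes the proof of (iii).
\end{proof}

For every bounded function $W$ with positive infimum, Lemma \ref{lem:transplant} and H\"older's inequality give
\begin{equation}\label{eq:holderW}
1-\Gamma\leq\av{U^q}\leq\av{UW}^q\av{W^{1-n}}^{1/n}.
\end{equation}
In particular,
\begin{equation}\label{eq:holder}
1-\Gamma\leq(1-by)^q\av{(1-b\psi)^{1-n}}^{1/n}\qquad\text{if }\ b\geq0,\quad b\|\psi\|_\infty<1.
\end{equation}
The next lemma shows that the remainder controls the imbalance with a constant larger than $4$ in every dimension.

\begin{lemma}\label{lem:key}
For all $n\geq2$, $\Gamma\geq\frac{33}8y^2$.
\end{lemma}

\begin{proof}
Let $n\geq4$ and $b=y/c$, so that $b\|\psi\|_\infty\leq b\sqrt c<1$. The power series of $(1-z)^{1-n}$ has positive coefficients, and the odd moments of $\psi$ and $\xi_1$ vanish. By Lemma \ref{lem:psi}(i),
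\[
\av{(1-b\psi)^{1-n}}\leq\av{(1-b\sqrt c\,\xi_1)^{1-n}}=(1-cb^2)^{-\frac{n-1}2}.
\]
The equality holds because, for $|\lambda|<1$, the function $\big(\sqrt{1-\lambda^2}/(1-\lambda\xi_1)\big)^{n-1}$ is the Jacobian of a M\"obius transformation of $\Sp^{n-1}$. Hence \eqref{eq:holder} gives
\[
1-\Gamma\leq\Big(1-\frac{y^2}c\Big)^{q/2}\leq1-\frac q{2c}y^2\leq1-\frac{33}8y^2.
\]

Let $n=2$ and $b=10y$. Then $b^2\psi^2\leq100\,k(1)^2<\frac14$, so
\[
\av{(1-b\psi)^{-1}}=\av{(1-b^2\psi^2)^{-1}}\leq1+\frac43\cdot\frac{100y^2}{9\pi^2}\leq1+1.6y^2.
\]
Thus $(1-\Gamma)^2\leq(1-10y^2)(1+1.6y^2)\leq1-8.4y^2$, and $\Gamma\geq4.2y^2$.

Let $n=3$ and $b=8y$. Then $z=b\psi$ satisfies $|z|\leq\frac12$ and $\av{z^2}\leq y^2/4$. Since $z$ is odd,
\[
\av{(1-z)^{-2}}=1+\Big\langle z^2\frac{3-z^2}{(1-z^2)^2}\Big\rangle\leq1+\frac54y^2.
\]
By \eqref{eq:holder} and the arithmetic--geometric mean inequality,
\[
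1-\Gamma\leq\tfrac23(1-8y^2)+\tfrac13\big(1+\tfrac54y^2\big)\leq1-4.9y^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PS}]
Let $v$ be the indicator of $\Omega\cap\{x\cdot\theta>0\}$. Then $|Dv|(\Omega)=\omega_{n-1}a(\theta)$ and
\[
\|v-v_\Omega\|_{L^p(\Omega)}\geq\omega_n^{\frac1p-1}\|v-v_\Omega\|_{L^1(\Omega)}=\tfrac12\omega_n^{1/p}\big(1-4m(\theta)^2\big).
\]
By Proposition \ref{prop:ball}, $I_p(\Omega)(1-4m(\theta)^2)\leq I_p(B)a(\theta)$ for every $\theta$. We average over $\theta$ and use $4y^2<4c<1$ together with Lemma \ref{lem:key}:
\[
\frac{I_p(\Omega)}{I_p(B)}\leq\frac{1-\Gamma}{1-4y^2}\leq1-(\Gamma-4y^2)\leq1-\frac\Gamma{33}.
\]
The theorem now follows from Lemma \ref{lem:transplant}.
\end{proof}

\section{The fence problem in dimension three}

The proof of Theorem \ref{thm:PS} worked because an imbalance $m$ was penalized by $4m^2$. In \eqref{eq:profile} the penalty is linear in $|m|$, whereas $\Gamma$ is only of order $y^2$ near the ball. So the plane cuts have to be corrected.

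\subsection{Setting and basic properties}
Let $K\subset\R^3$ be bounded, open and convex, with $|K|=4\pi/3$. We center $K$ as in Section 3 and keep the notation of that section. The origin belongs to $K$, since otherwise $K$ would lie in an open half-space bounded by a plane through the origin, contrary to \eqref{eq:center}. If $\rho$ is the radial function of $K$, then $U=\rho^3$, $a(\theta)=\av{\rho^2}_\theta$, and
\begin{equation}\label{eq:F}
\Gamma=\av{F(\rho)},\qquad F(\rho):=\tfrac13-\rho^2+\tfrac23\rho^3=\tfrac13(1-\rho)^2(1+2\rho).
\end{equation}
By Lemma \ref{lem:psi}, $y\leq\frac14$ and $|\psi|\leq\frac14$. Put
\[
\e:=\max\Big\{0,\,1-\frac{L(K)}\pi\Big\},\qquad f(r):=1-(1-2r)^{2/3},\quad0\leq r\leq\tfrac12.
\]
The function $f$ is convex, with $f(0)=0$ and $f'\geq\frac43$. By \eqref{eq:profile},
\begin{equation}\label{eq:basic}
1-\frac{P(E;K)}\pi\leq f(r)+\e\quad\text{if }\ |E|=\big(\tfrac12-r\big)|K|,\quad0\leq r<\tfrac12.
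\end{equation}
Our aim is to prove $\A(K)^2\leq12000\,\e$. Since $\A(K)\leq2$, we assume from now on that
\begin{equation}\label{eq:small}
\e\leq\tfrac1{300}.
\end{equation}

To average \eqref{eq:basic} over directions, we bound $f$ by the parabolas
\[
T_s(r):=f(s)+\frac{f'(s)}{2s}(r^2-s^2),\qquad0<s\leq\tfrac14.
\]
Note that $\av{T_s(m)}=T_s(y)$.

\begin{lemma}\label{lem:parabola}
For $0<s\leq\frac14$ we have $f\leq T_s$ on $[0,\frac12]$. Moreover, $T_s(0)$ is increasing in $s$.
\end{lemma}

\begin{proof}
Let $x=\big(\frac{1-2r}{1-2s}\big)^{1/3}\geq0$, so that $r-s=\frac12(1-2s)(1-x^3)$. Then
\[
\frac{T_s(r)-f(r)}{(1-2s)^{2/3}}=x^2-1+\frac23(1-x^3)+\frac{1-2s}{6s}(1-x^3)^2.
\]
Since $\frac{1-2s}{6s}\geq\frac13$, the right side is at least $\frac13x^2(x^4-4x+3)\geq0$. Next, the derivative of $T_s(0)$ with respect to $s$ is $\frac12(f'(s)-sf''(s))$, which is positive for $s<\frac38$.
\end{proof}

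\subsection{A priori estimates}
The plane cuts alone already show that the imbalance is small and that the origin is not close to $\partial K$.

\begin{lemma}\label{lem:apriori}
Under \eqref{eq:small}, we have $y<\frac1{10}$, and $\rho\geq\frac16$ on $\Sp^2$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:basic} to the smaller side of $\theta^\perp$ gives $1-a(\theta)\leq f(|m(\theta)|)+\e$. We average and use Lemma \ref{lem:parabola} with $s=y$ to get
\begin{equation}\label{eq:linear}
\Gamma\leq f(y)+\e.
\end{equation}
This also holds if $y=0$. The odd function $z=3\psi$ satisfies $|z|\leq\frac34$, so by Lemma \ref{lem:psi}(iii),
\[
\av{(1-z)^{-2}}=1+3\av{z^2}+\Big\langle z^4\frac{5-3z^2}{(1-z^2)^2}\Big\rangle\leq1+\frac{27}{256}+17.31\cdot\frac{81}{8000}<1.281.
\]
Suppose that $y\geq\frac1{10}$. Then $1-3y\leq\frac78(1-2y)$, and \eqref{eq:holder} with $b=3$ gives
\[
1-\Gamma\leq\big(1.281\cdot\tfrac{49}{64}\big)^{1/3}(1-2y)^{2/3}\leq0.994\,(1-2y)^{2/3}.
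\]
With \eqref{eq:linear} and $y\leq\frac14$, this yields $\e\geq0.006\cdot2^{-2/3}>\frac1{300}$, a contradiction. Hence $y<\frac1{10}$. Since $f(\frac1{10})<0.14$, it follows from \eqref{eq:linear} that $\Gamma<0.15$.

Now suppose that $d:=\min\rho<\frac16$. By convexity there is a unit vector $e$ such that $\rho(\xi)\,t\leq d$ for all $\xi$, where $t=\xi\cdot e$. For $t_0>0$ we have $\rho^3t_+\leq t_0\rho^3+d^3t^{-3}(t-t_0)_+$, and therefore
\[
\av{\rho^3t_+}\leq t_0+\frac{d^3}2\int_{t_0}^\infty\frac{t-t_0}{t^3}\,dt=t_0+\frac{d^3}{4t_0}.
\]
Take $t_0=d^{3/2}/2$. By \eqref{eq:center}, $\av{\rho^3|t|}=2\av{\rho^3t_+}\leq2d^{3/2}<0.14$. We apply \eqref{eq:holderW} with $W=1+5|t|$, for which $\av{W^{-2}}=\frac16$. This gives $(1-\Gamma)^3\leq1.7^2/6<\frac12$, which contradicts $\Gamma<0.15$.
\end{proof}

\subsection{Improving the plane cuts by cones}
Put $\rho_1=\min\{\rho,1\}$. The following lemma bounds the area of a cone without any assumption on the derivatives of $\rho$.

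\begin{lemma}\label{lem:cone}
Let $\theta\in\Sp^2$ and $0\leq h\leq\frac16$. There is a set $E\subset K$ such that
\[
\frac{|E|}{|K|}=\frac12-m(\theta)+\frac h4\av{\rho_1^2}_\theta,\qquad
\frac{P(E;K)}\pi\leq a(\theta)+\frac{h^2}2\av{\rho_1^{-1}}_\theta.
\]
\end{lemma}

\begin{proof}
The planar convex set $D=K\cap\B\cap\theta^\perp$ has area $\pi\av{\rho_1^2}_\theta$. Let $g$ be its gauge function, and set
\[
E=\big(K\cap\{x\cdot\theta<0\}\big)\cup\big\{x+s\theta:\ x\in D,\ 0\leq s<h(1-g(x))\big\}.
\]
By Lemma \ref{lem:apriori}, $h\theta\in\overline K$. Hence the added cone lies in $K$. Its volume is $\frac h3\pi\av{\rho_1^2}_\theta$, which gives the first formula. From $\sqrt{1+s^2}\leq1+s^2/2$ we obtain
\[
P(E;K)\leq\pi a(\theta)+\frac{h^2}2\int_D|\nabla g|^2.
\]
In polar coordinates on $\theta^\perp$ we have $g=r\,w(\phi)$, where $w=1/\rho_1\geq1$ is Lipschitz. Convexity of $g$ means that $w''+w\geq0$ in the sense of distributions. Testing this with the nonnegative function $1-1/w$ gives $\int(w'/w)^2d\phi\leq\int(w-1)\,d\phi$. Hence
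\[
\int_D|\nabla g|^2=\frac12\int_0^{2\pi}\Big(1+\frac{w'^2}{w^2}\Big)d\phi\leq\frac12\int_0^{2\pi}w\,d\phi=\pi\av{\rho_1^{-1}}_\theta.\qedhere
\]
\end{proof}

We fix the constants
\[
r_0:=\frac1{22},\qquad\delta:=T_{r_0}(0)=0.03028\ldots<\frac1{33},\qquad\alpha:=\frac{f'(r_0)}{2r_0}=15.140\ldots,
\]
and define
\[
G(\rho):=\tfrac12F(\rho_1),\qquad
\Phi(y):=\begin{cases}\alpha y^2&\text{if }y\leq r_0,\\ f(y)-\delta&\text{if }y\geq r_0.\end{cases}
\]
Thus $\Phi(y)=T_s(y)-\delta$ with $s=\max\{y,r_0\}$. Lemma \ref{lem:parabola} with $s=r_0$ shows that $\Phi(y)\leq\alpha y^2$. The next lemma replaces the linear penalty in \eqref{eq:linear} by $\Phi$.

\begin{lemma}\label{lem:upper}
Under \eqref{eq:small}, $\Gamma\leq\Phi(y)+\av{G(\rho)}+\e$.
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq:pointwise}
\frac{\rho_1^2}{18}-\frac1{72\rho_1}+G(\rho)\geq\frac1{33}\qquad\text{for }\rho\geq\frac16.
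\end{equation}
If $\rho\geq\frac12$, let $x=1-\rho_1\in[0,\frac12]$. Then $G\geq x^2/3$ and $1/\rho_1\leq1+x+2x^2$. So the left side is at least
\[
\frac1{24}-\frac x8+\frac{13}{36}x^2\geq\frac1{24}-\frac9{832}>\frac1{33}.
\]
Since $F$ decreases on $[0,1]$, the left side is at least $\frac1{12}-\frac1{24}$ for $\rho\in[\frac13,\frac12]$, and at least $\frac{10}{81}-\frac1{12}$ for $\rho\in[\frac16,\frac13]$. Both numbers exceed $\frac1{33}$.

Let $s=\max\{y,r_0\}$ and $\gamma(\theta)=\av{G(\rho)}_\theta\geq0$. We claim that
\begin{equation}\label{eq:claim}
1-a(\theta)\leq T_s(m(\theta))-\delta+\gamma(\theta)+\e\qquad\text{for all }\theta\in\Sp^2.
\end{equation}
Both sides are even in $\theta$, so we may assume $m=m(\theta)\geq0$. Put
\[
v=\tfrac1{24}\av{\rho_1^2}_\theta,\qquad X=\tfrac1{72}\av{\rho_1^{-1}}_\theta.
\]
For $0\leq\lambda\leq1$, the cone of height $\lambda/6$ reduces the imbalance by $\lambda v$ and adds at most $\lambda^2X$ to the normalized area. Averaging \eqref{eq:pointwise} over $\Sp^2\cap\theta^\perp$ gives
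\begin{equation}\label{eq:X}
X\leq\tfrac43v-\delta+\gamma.
\end{equation}

If $m\geq v$, take $\lambda=1$. By \eqref{eq:basic}, $f'\geq\frac43$ and \eqref{eq:X},
\[
1-a\leq X+f(m-v)+\e\leq X-\tfrac43v+f(m)+\e\leq f(m)-\delta+\gamma+\e.
\]
Then \eqref{eq:claim} follows from Lemma \ref{lem:parabola}.

If $m<v$, take $\lambda=m/v$. The resulting cut bisects $K$, so $1-a\leq\lambda^2X+\e$. Now $\frac43v\leq f(v)\leq T_s(v)$, and $T_s(0)\geq\delta$ by Lemma \ref{lem:parabola}. Hence \eqref{eq:X} gives
\[
\lambda^2X\leq\lambda^2\big(T_s(0)-\delta+\gamma\big)+\frac{f'(s)}{2s}m^2\leq T_s(m)-\delta+\gamma.
\]
This proves \eqref{eq:claim}. Averaging it over $\theta$ proves the lemma.
\end{proof}

\subsection{A finer lower bound for the remainder}
We now refine Lemma \ref{lem:key}, taking into account that the part $\av{G(\rho)}$ of the remainder has been used.

\begin{lemma}\label{lem:lower}
For every $\lambda\in[0,1]$,
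\[
\Gamma-\av{G(\rho)}\geq1.4\,\lambda y-0.029\,\lambda^2.
\]
\end{lemma}

\begin{proof}
For $z<1$, maximizing over $\rho\geq0$ gives
\[
\tfrac23z(\rho^3-1)-F(\rho)\leq z^2p(z),\qquad p(z):=\frac13\left(\frac1{(1-z)^2}+\frac2{1-z}\right).
\]
The function $F-G$ equals $F$ for $\rho\geq1$ and $F/2$ for $\rho\leq1$. It is nonnegative, so only values of $\rho$ for which $z(\rho^3-1)\geq0$ need to be considered in the estimate
\begin{equation}\label{eq:fenchel}
\tfrac23z(\rho^3-1)-(F-G)(\rho)\leq Q(z):=\begin{cases}z^2p(z)&\text{if }0\leq z<1,\\ 2z^2p(2z)&\text{if }z\leq0.\end{cases}
\end{equation}

Let $0\leq z\leq0.525$. Since $p$ is convex, $p(0)=1$ and $2p(-1.05)<0.81$, we have $2p(-2z)\leq2-\frac94z$. Also
\[
p(z)=1+\frac43z+z^2\frac{5-4z}{3(1-z)^2}\leq1+\frac43z+4.285z^2.
\]
Using $\frac{11}{12}z\geq1.745z^2$, we obtain $p(z)+2p(-2z)\leq3+2.54z^2$. Therefore
\[
\tfrac12\big(Q(z)+Q(-z)\big)\leq1.5z^2+1.27z^4\qquad\text{for }|z|\leq0.525.
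\]

We apply \eqref{eq:fenchel} with $z=2.1\lambda\psi(\xi)$ and average over $\xi$. This function is odd, it is bounded by $0.525$, and $\av{z(\rho^3-1)}=2.1\lambda y$. By \eqref{eq:F} and Lemma \ref{lem:psi}(iii),
\[
1.4\lambda y-\big(\Gamma-\av{G(\rho)}\big)\leq\lambda^2\left(1.5\cdot\frac{2.1^2}{256}+1.27\cdot\frac{2.1^4}{8000}\right)\leq0.029\lambda^2.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:fence}]
Assume \eqref{eq:small}. By Lemmas \ref{lem:upper} and \ref{lem:lower},
\[
\e\geq1.4\lambda y-0.029\lambda^2-\Phi(y)\qquad\text{for all }\lambda\in[0,1].
\]
If $y\leq r_0$, we choose $\lambda=22y$ and get
\[
\e\geq(30.8-14.036-\alpha)y^2\geq y^2.
\]
Otherwise $r_0<y<\frac1{10}$ by Lemma \ref{lem:apriori}. Since $f$ is convex and $f(\frac1{10})<0.14$, we have $f(y)\leq1.4y$. Choosing $\lambda=1$ gives
\[
\e\geq\delta-0.029>0.001\geq y^2/10.
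\]
In both cases $y^2\leq10\e$.

Next, $0\leq G\leq F/2$ and $\Phi(y)\leq16y^2$. So Lemma \ref{lem:upper} gives $\Gamma/2\leq16y^2+\e\leq161\e$. By Lemma \ref{lem:transplant},
\[
\A(K)^2\leq36\,\Gamma\leq11592\,\e.
\]
Hence $\A(K)^2\leq12000\,\e$, whether or not \eqref{eq:small} holds.

If $K$ is a ball, there is nothing to prove. Otherwise $\A(K)>0$, so $\e>0$ and $L(K)=\pi(1-\e)$. Since $L(B)=\pi$ by Proposition \ref{prop:ball}, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\geq2/3$, inequality \eqref{eq:profile} gives $h_s(K)=L(K)(|K|/2)^{-s}$ for every bounded open convex set $K\subset\R^3$. We apply this to $K$ and to $B$ and use Theorem \ref{thm:fence}.
\end{proof}

\end{document}
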